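\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newcommand{\pat}{\partial_t}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathbb{I}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Shock-free admissible weak solutions to the compressible Euler equations with smooth initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
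\maketitle

\textbf{Abstract:} We study the isentropic Euler equations with pressure $\rho^\gamma$, $1<\gamma<3$, in two or more space dimensions, for $C^\infty$ data generating a generic planar compression wave. We prove that after the wave breaks, the flow can be continued in infinitely many ways by bounded weak solutions which conserve energy locally and contain no shock. Their density is continuous in all of space-time, and at each time their velocity is continuous outside a discrete set of points. Such points cannot be avoided altogether. The main tool is a convex integration theorem for continuous solutions in which sound waves carry energy, so that the oscillating region can invade a smooth flow without creating a jump. We apply it to a subsolution built from the three branches of the multivalued wave and a family of thin cones.

\section{Introduction}

The subject of this paper is the isentropic Euler system
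\begin{align}
\pat\rho+\Div(\rho v)&=0,\label{eq:CE}\\
\pat(\rho v)+\Div(\rho v\otimes v)+\nabla p(\rho)&=0\label{eq:ME}
\end{align}
in $\R^d$, $d\geq2$, with $p(\rho)=\rho^\gamma$ and smooth initial data $(\rho^0,v^0)$. A weak solution is called \textit{admissible} if the energy $\cE=\frac12\rho|v|^2+\frac{p}{\gamma-1}$ satisfies
\begin{equation}\label{eq:EI}
\pat\cE+\Div\big((\cE+p)v\big)\leq0
\end{equation}
in the sense of distributions, including the initial time. A bounded admissible solution agrees with the smooth one for as long as the latter exists \cite{Daf}. Compression waves, however, break in finite time. The classical continuation then contains a shock, a hypersurface across which density and velocity jump and on which energy is lost, see \cite{Daf}, \cite{Leb}.

De Lellis and Sz\'ekelyhidi \cite{DLSz1}, \cite{DLSz2} discovered that \eqref{eq:EI} does not ensure uniqueness for bounded data. Chiodaroli, De Lellis and Kreml \cite{CDK} obtained non-uniqueness from Lipschitz data, and Klingenberg and Markfelder \cite{KM} did so with equality in \eqref{eq:EI}. Chiodaroli, Kreml, M\'acha and Schwarzacher \cite{CKMS} reached $C^\infty$ data: for $d=\gamma=2$ they designed a smooth compression wave with infinitely many admissible continuations. The density of these solutions jumps across two surfaces, and between them the velocity is only known to be bounded. The authors of \cite{CKMS} left open how regular such non-standard solutions can be.

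Continuous non-standard solutions are known in other situations. Giri and Kwon \cite{GK} constructed non-unique admissible solutions in $C^\alpha$, $\alpha<\frac17$, on $\T^3$, from data which are themselves rough. Mao and Qu \cite{MQ} reach every $\alpha<\frac13$ without imposing \eqref{eq:EI}. Chen, Vasseur and Yu \cite{CVY} treat continuous weak solutions of certain one-dimensional systems. None of these results continues an admissible solution through a singularity.

This raises a basic question: do the equations and the energy inequality force a breaking wave to turn into a shock? We show that they do not. Write $x=(x_1,y)$ with $y\in\R^{d-1}$. Our data are the planar simple waves whose first singularity is non-degenerate, see Definition \ref{d:wave}. Such a wave breaks at a time $T$ along a set $\Sigma_0=\{t=T,\ x_1=x_*\}$.

\begin{theorem}\label{t:main}
Let $d\geq2$ and $1<\gamma<3$, and let $(\rho^0,v^0)\in C^\infty(\R^d)$ be a generic compression wave. There are $T_1>T$ and infinitely many bounded weak solutions of \eqref{eq:CE}--\eqref{eq:ME} on $[0,T_1)\times\R^d$, $1$-periodic in $y$ and with $\inf\rho>0$, which have the following properties.
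\begin{itemize}
\item[(i)] They equal the smooth solution for $t<T$ and satisfy \eqref{eq:EI} with equality.
\item[(ii)] The density is continuous on $[0,T_1)\times\R^d$.
\item[(iii)] The velocity is continuous outside $\Sigma_0$ and a family of smooth arcs $t\mapsto(t,x(t))$ which is locally finite in $\{t>T\}$. For every $t$, the map $v(t,\cdot)$ is continuous except at finitely many points per period.
\end{itemize}
\end{theorem}

The discontinuities thus lie in a set of codimension two in space-time, and there is no front of any kind. The arcs cannot be removed.

\begin{theorem}\label{t:sharp}
For the same data, no bounded admissible solution on $[0,T')\times\R^d$, $T'>T$, which is periodic in $y$ and has $\inf\rho>0$, is continuous outside $\Sigma_0$.
\end{theorem}

Theorem \ref{t:main} is local in time, concerns planar data, and gives no modulus of continuity. Its proof has two new ingredients. The first is Proposition \ref{p:main}, which produces continuous solutions from a subsolution and controls their amplitude up to the boundary of the oscillating region. Shear oscillations transport energy at a speed comparable to their amplitude, so they cannot feed a moving boundary on which the amplitude vanishes. We use sound waves for this purpose, and absorb their steepening in the Reynolds stress. This handles boundaries which move slowly through the gas, whereas a breaking wave needs a supersonic one. The second ingredient is to cover the supersonic boundary by thin cones. Their sides move slowly, and only their tips are fast.

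The iteration in stages and steps goes back to Nash \cite{Nash}, and for continuous Euler flows to \cite{DLSz3}. The use of cubic averages to produce an energy flux comes from Isett \cite{Is} and De Lellis and Kwon \cite{DK}. The energy flux was included in the differential inclusion by Gebhard and Kolumb\'an \cite{GeKo} and by Markfelder \cite{Ma}. Acoustic corrections of a different kind appear in \cite{MQ}. The alternating sum of branches in Section \ref{s:cw} is Brenier's transport-collapse \cite{Br}. Theorem \ref{t:sharp} is an elementary complement, which uses the convexity of the momentum flux as in Sideris \cite{Si1}, \cite{Si2}, and the idea of Dafermos \cite{Daf2} that continuous solutions have straight characteristics.

Section \ref{s:cw} describes the compression wave. In Section \ref{s:ss} we define subsolutions and pass from them to solutions. The subsolution is constructed in Section \ref{s:main}. Section \ref{s:last} proves Theorem \ref{t:sharp} and completes the proof of Theorem \ref{t:main}.

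\begin{remark}
We write $m=\rho v$, $U=(\rho,m)$ and $c=\sqrt{p'(\rho)}$, and abbreviate \eqref{eq:CE}--\eqref{eq:ME} as $\pat U+\Div F(U)=0$. From now on $y$ ranges over $\T^{d-1}$, where $\T=\R/\mathbb Z$. The mean over $\theta\in\T$ is denoted by $\av{\cdot}$, and $a_\pm=\max\{\pm a,0\}$ for real quantities $a$.
\end{remark}

\section{Smooth compression wave}\label{s:cw}

Fix $w\in\R$. For $\lambda>w$ let $\cU(\lambda)$ be the state with
\[
v=v_1e_1,\qquad v_1+c=\lambda,\qquad v_1-\frac{2c}{\gamma-1}=w.
\]
Then $\cU'=\rho_\lambda(1,\lambda e_1)$ with $\rho_\lambda>0$. The function $\cU(\lambda(t,x_1))$ solves the Euler system whenever $\lambda$ is a smooth solution of the Burgers equation $\pat\lambda+\lambda\partial_1\lambda=0$.

\begin{definition}\label{d:wave}
A generic compression wave is a datum $\cU(\lambda^0(x_1))$ such that $\lambda^0>w$ is smooth, $(\lambda^0)'$ has compact support and attains a negative minimum $-1/T$ at exactly one point $u_*$, and $(\lambda^0)'''(u_*)>0$.
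\end{definition}

The characteristics are $x_1=X(t,u):=u+t\lambda^0(u)$. The solution is smooth for $t<T$ and continuous for $t\leq T$, and it breaks at $x_*=X(T,u_*)$. Let $\rho_*$ be its density there.

Take $T_1>T$ close to $T$. For $T<t\leq T_1$ the derivative $\partial_uX$ has exactly two zeros $u_l(t)<u_*<u_r(t)$. They depend smoothly on $t$, with $\dot u_r>0$, and $\lambda^0$ is strictly decreasing in a neighborhood of $[u_l,u_r]$. Define the two \textit{folds} $x_l(t)=X(t,u_r(t))$ and $x_r(t)=X(t,u_l(t))$. They satisfy $x_l<x_r$, $\dot x_l=\lambda^0(u_r)$ and $\dot x_r=\lambda^0(u_l)$. Put
\[
\Omega_0=\{T<t\leq T_1,\ x_l<x_1<x_r\},\qquad \Gamma=\{T<t\leq T_1,\ x_1\in\{x_l,x_r\}\}.
\]
In $\Omega_0$ the equation $X(t,u)=x_1$ has three roots $u_1<u_2<u_3$. Let $\lambda_i=\lambda^0(u_i)$ and $U_i=\cU(\lambda_i)$, so that $\lambda_1>\lambda_2>\lambda_3$. The branch $U_1$ is a smooth solution in all of $\{x_1<x_r\}$, and $U_3$ is one in all of $\{x_1>x_l\}$. On the right fold $U_2=U_1$, and on the left fold $U_2=U_3$. Hence the function
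\[
\overline U=U_1-U_2+U_3\quad\text{in }\Omega_0,
\]
extended by the single-valued wave elsewhere, is continuous on $[0,T_1]\times\R^d$. So is
\[
\mu=\frac{c^2\rho_\lambda^2}{\rho}\Big|_{\lambda=\lambda^0(u_*)}(\lambda_1-\lambda_2)(\lambda_2-\lambda_3),
\]
which is positive in $\Omega_0$ and is extended by zero.

\begin{lemma}\label{l:three}
For a smooth function $G$ of the state put $[G]=G(U_1)-G(U_2)+G(U_3)-G(\overline U)$. Then $|[G]|\leq C_G\,\mu$. Moreover, uniformly in $\Omega_0$ as $T_1\to T$,
\[
[\rho v_1^2+p]=(\gamma+1+o(1))\mu,\qquad[\cE]=(2+o(1))\mu.
\]
\end{lemma}
\begin{proof}
We have
\[
[G]=\int_0^1\!\!\int_0^1D^2G\big(U_2+s(U_1-U_2)+s'(U_3-U_2)\big)(U_1-U_2,U_2-U_3)\,{\rm d}s\,{\rm d}s'.
\]
Also $U_i-U_{i+1}=(\lambda_i-\lambda_{i+1})(\cU'+o(1))$, with $\cU'$ evaluated at $\lambda^0(u_*)$. Along $\cU$ we have ${\rm d}v_1=c\,{\rm d}\rho/\rho$. The two Hessians in this direction are therefore $2\rho\,{\rm d}v_1^2+p''{\rm d}\rho^2=(\gamma+1)c^2{\rm d}\rho^2/\rho$ and $\rho\,{\rm d}v_1^2+p''{\rm d}\rho^2/(\gamma-1)=2c^2{\rm d}\rho^2/\rho$.
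\end{proof}

\section{Subsolutions}\label{s:ss}

Let $\cQ=(0,T_1)\times\R\times\T^{d-1}$ and $\kappa=\frac1{\gamma-1}-\frac d2$. We consider unknowns $Z=(\rho,m,S,P,q)$, where $S$ is a symmetric matrix, $P$ a scalar and $q$ a vector, and the linear system
\begin{equation}\label{eq:lin}
\pat\rho+\Div m=0,\qquad\pat m+\Div S=0,\qquad\pat E+\Div q=0,\qquad\text{where }E:=\tfrac12\tr S+\kappa P.
\end{equation}
To a state $U$ we associate
\[
\cZ(U)=\big(\rho,\ m,\ \rho v\otimes v+p\,\id,\ p,\ (\cE+p)v\big),
\]
for which $E=\cE$. Thus $\cZ(U)$ solves \eqref{eq:lin} exactly when $U$ is a weak solution with equality in \eqref{eq:EI}. For a general $Z$ with $\rho>0$ we define the \textit{defect} $(R,h,\varphi)$ by
\begin{equation}\label{eq:defect}
S=\rho v\otimes v+p(\rho)\id+R,\qquad P=p(\rho)+h,\qquad q=(E+p(\rho))v+Rv+\varphi.
\end{equation}
Then $(\rho,v,R,h,\varphi)$ are smooth coordinates for $Z$, and $E=\cE+\frac12\tr R+\kappa h$.

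Fix $\Lambda\geq4$. In this section $\ep_0$, $c_1$ and $C$ are positive constants depending only on $d,\gamma,\rho_*,\Lambda$. The constant $\ep_0$ is small and will be chosen in Section \ref{ss:stage}, subject also to $|\kappa|\ep_0\leq\frac14$.

\begin{definition}
Let $\Omega\subset\cQ$ be open and let $\delta:\Omega\to(0,1]$ be continuous. A bounded distributional solution $Z$ of \eqref{eq:lin} in $\cQ$ with $\inf\rho>0$ is a subsolution of size $\delta$ in $\Omega$ if
\begin{itemize}
\item[(i)] its defect vanishes outside $\Omega$;
\item[(ii)] in $\Omega$, $Z$ is continuous, $\varphi/\delta$ is bounded, and
\begin{equation}\label{eq:sub}
\delta\leq R_{ii}\leq\Lambda\delta,\qquad|R_{ij}|\leq\frac{\delta}{4d}\quad(i\neq j),\qquad0<h\leq\ep_0\delta.
\end{equation}
\end{itemize}
Its amplitude is the function
\[
A=\sqrt\delta+\frac{(|\varphi|-c_1h)_+}{\delta}.
\]
\end{definition}

\begin{propo}\label{p:main}
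Let $Z$ be a subsolution of size $\delta$ in $\Omega$, with $|\rho-\rho_*|\leq\rho_*/4$ in $\Omega$. Then there is a bounded weak solution $(\tilde\rho,\tilde v)$ in $\cQ$, with equality in \eqref{eq:EI}, which equals $(\rho,v)$ outside $\Omega$, is continuous in $\Omega$, and satisfies there
\[
|\tilde\rho-\rho|\leq\frac{\rho_*}{12}\sqrt\delta,\qquad|\tilde v-v|\leq CA.
\]
\end{propo}

The term $-c_1h$ in $A$ is essential. It says that an energy flux of the same order as the stress can be produced by oscillations whose amplitude tends to zero with $\delta$.

By a \textit{correction} we mean a bounded solution of \eqref{eq:lin} in $\cQ$ which is continuous in $\Omega$ and zero outside. The proposition follows by iterating the next lemma.

\begin{lemma}\label{l:stage}
Let $Z$ be a subsolution of size $\delta$ in $\Omega$, with $|\rho-\rho_*|\leq\rho_*/3$ in $\Omega$. Let $\delta'$ be continuous with $0<\delta'\leq\delta/8$. By adding a correction to $Z$ one can obtain $\tilde Z$ such that, in $\Omega$,
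\[
\tilde h>0,\qquad|\tilde R-\delta'\id|+\tilde h+|\tilde\varphi|\leq(\delta')^2,\qquad|\tilde\rho-\rho|\leq\frac{\rho_*}{24}\sqrt\delta,\qquad|\tilde v-v|\leq CA.
\]
\end{lemma}

\subsection{Plane waves}

For $\sigma\in\R$ and a unit vector $\xi$, let $\cN(\sigma,\xi)$ be the linear space of those $Z$ which satisfy
\[
m\cdot\xi=\sigma\rho,\qquad S\xi=\sigma m,\qquad q\cdot\xi=\sigma E.
\]
We localize waves with values in this space by the potential construction of Rai\c t\u a \cite{Ra}.

\begin{lemma}\label{l:loc}
Let $B$ be a ball in space-time and let $Y\in C_c(B\times\T;\cN(\sigma,\xi))$ have zero mean in $\theta$. For every $\ep>0$ there are $n>0$ and a solution $Z'\in C_c^\infty(B)$ of \eqref{eq:lin} with $|Z'(t,x)-Y(t,x,n(\xi\cdot x-\sigma t))|<\ep$.
\end{lemma}
\begin{proof}
Let $L(\zeta)$, $\zeta\in\R^{1+d}$, be the symbol of \eqref{eq:lin}. At $\zeta_0=(-\sigma,\xi)$ it is onto and has kernel $\cN(\sigma,\xi)$. Put
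\[
D=\det(LL^T),\qquad\Pi=D\,{\rm Id}-L^T{\rm adj}(LL^T)L.
\]
Then $\Pi$ is a homogeneous polynomial of degree $k=2(d+2)$ with $L\Pi\equiv0$. Moreover $\Pi(\zeta_0)/D(\zeta_0)$ is the orthogonal projection onto $\cN(\sigma,\xi)$. By uniform approximation we may assume that $Y$ is the real part of a finite sum $\sum_{l\geq1}a_l(t,x)e^{2\pi il\theta}$, where $a_l\in C_c^\infty(B)$ takes values in the complexified kernel. The real part of
\[
\sum_l\frac{\Pi(\nabla_{t,x})\big(a_le^{2\pi iln(\xi\cdot x-\sigma t)}\big)}{D(\zeta_0)(2\pi iln)^k}
\]
solves \eqref{eq:lin} and differs from the required function by $O(1/n)$.
\end{proof}

The Galilean boost by a vector $b$ is the linear map which fixes $\rho$ and $P$ and acts by
\begin{gather*}
m\mapsto m+\rho b,\qquad S\mapsto S+m\otimes b+b\otimes m+\rho\, b\otimes b,\\
q\mapsto q+Sb+\tfrac12|b|^2m+\big(E+m\cdot b+\tfrac12\rho|b|^2\big)b.
\end{gather*}
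It adds $b$ to $v$, leaves the defect unchanged, and maps $\cN(\sigma,\xi)$ onto $\cN(\sigma+b\cdot\xi,\xi)$. In the proofs of the next two lemmas we may therefore assume $v=0$. In both, $Z$ is a single state and $Z^\sharp$ is a function of $\theta\in\T$.

\begin{lemma}[Shear waves]\label{l:shear}
Let $\tau\perp\xi$ be unit vectors and let $\psi\in C(\T)$ have zero mean. Put $r=\rho\av{\psi^2}$ and $\phi=\frac12\rho\av{\psi^3}$, and define $Z^\sharp$ by $\rho^\sharp=\rho$, $h^\sharp=h$ and
\[
v^\sharp=v+\psi\tau,\qquad R^\sharp=R-r\,\tau\otimes\tau,\qquad\varphi^\sharp=\varphi-\phi\tau-\psi\,(\xi\cdot R\tau)\xi.
\]
Then $Z^\sharp-Z$ has zero mean and takes values in $\cN(v\cdot\xi,\xi)$.
\end{lemma}
\begin{proof}
For $v=0$ we have $Z^\sharp-Z=(0,\rho\psi\tau,(\rho\psi^2-r)\tau\otimes\tau,0,q')$, where
\[
q'=\big(\tfrac12\rho\psi^3-\phi\big)\tau+\psi\big\{(E-\tfrac r2+p)\tau+R^\sharp\tau-(\xi\cdot R\tau)\xi\big\}.
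\]
The vector in braces is independent of $\theta$ and orthogonal to $\xi$.
\end{proof}

\begin{lemma}[Sound waves]\label{l:sound}
Let $|\rho-\rho_*|\leq\rho_*/2$, let $\Delta:=|\sigma-v\cdot\xi-c(\rho)|\leq1$, and let $h_0\geq0$ be smaller than a constant depending on $\gamma,\rho_*$. There is $Z^\sharp$, continuous in $(Z,h_0,\theta)$ and equal to $Z$ if $h_0=0$, such that $Z^\sharp-Z$ has zero mean, takes values in $\cN(\sigma,\xi)$, and
\begin{gather*}
h^\sharp=h-h_0,\qquad|\rho^\sharp-\rho|+|v^\sharp-v|\leq C\sqrt{h_0},\qquad|R^\sharp-R|\leq C\big(h_0+\Delta\sqrt{h_0}\big),\\
\Big|\varphi^\sharp-\varphi+\frac{2c}{\gamma-1}h_0\,\xi\Big|\leq C\sqrt{h_0}\,\big(h_0+\Delta\sqrt{h_0}+|R|+|h|\big).
\end{gather*}
\end{lemma}
\begin{proof}
Let $v=0$. Put $\rho'=a\cos2\pi\theta$ and $p^\sharp=p(\rho+\rho')$. Since $p$ is strictly convex, the condition $\av{p^\sharp}=p+h_0$ determines $a\geq0$ continuously, and $a$ is comparable to $\sqrt{h_0}$. Let $\Theta=\sigma^2(\rho')^2/(\rho+\rho')$. Define $Z^\sharp-Z=(\rho',m',S',P',q')$ by
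\[
m'=\sigma\rho'\xi,\qquad P'=p^\sharp-\av{p^\sharp},\qquad S'=\sigma^2\rho'\,\xi\otimes\xi+\beta\,(\id-\xi\otimes\xi),\qquad q'=\sigma E'\xi.
\]
Here $\beta$ is determined by $\tr S'=d\,P'+\Theta-\av\Theta$, so that
\[
E'=\frac{P'}{\gamma-1}+\frac{\Theta-\av\Theta}2.
\]
This function has zero mean and takes values in $\cN(\sigma,\xi)$. It gives $h^\sharp=h-h_0$ and $v^\sharp=\sigma\rho'\xi/(\rho+\rho')$.

Next, $R^\sharp-R=S'-(p^\sharp-p)\id-\Theta\,\xi\otimes\xi$. This matrix has the eigenvector $\xi$, with eigenvalue $(\sigma^2-c^2)\rho'+O(a^2)$. It is a multiple of the identity on $\xi^\perp$, and its trace is $-d\,h_0-\av\Theta=O(a^2)$. The bound on $R^\sharp-R$ follows.

Finally, \eqref{eq:defect} gives
\[
\varphi^\sharp-\varphi=\sigma\Big(E'-\frac\gamma{\gamma-1}\frac{p^\sharp\rho'}{\rho+\rho'}\Big)\xi+O\big(a(a^2+|R^\sharp|+|h^\sharp|)\big).
\]
By Taylor's formula, up to errors $O(a^3+\Delta a^2)$,
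\[
\frac{p^\sharp-p}{\gamma-1}-\frac\gamma{\gamma-1}\frac{p^\sharp\rho'}{\rho+\rho'}=-\frac{c^2(\rho')^2}{2\rho}=-\frac\Theta2,\qquad\frac{\av\Theta}2=\frac{h_0}{\gamma-1}.
\]
Hence the expression in large parentheses equals $-2h_0/(\gamma-1)$, up to the same errors.
\end{proof}

\subsection{Proof of Lemma \ref{l:stage}}\label{ss:stage}

We call an error \textit{negligible} if it can be made smaller than any positive continuous function on $\Omega$ given in advance. We use Whitney coverings of $\Omega$. These are locally finite coverings by balls $B_j\Subset\Omega$, with radii below any prescribed positive continuous function, which split into $N_0=N_0(d)$ families of pairwise disjoint balls. Let $\chi_j\in C_c(B_j)$ be non-negative with $\sum\chi_j^2=1$.

Suppose that on each ball of one family we are given a wave $Z^\sharp-Z$ as in Lemma \ref{l:loc}, and that these waves are uniformly bounded. The sum of the solutions provided by that lemma is then a correction, since it is bounded and converges in $L^1_{\rm loc}(\cQ)$. After it is added, the state at each point differs negligibly from $Z^\sharp(\theta)$ for some $\theta$. We refer to this operation as \textit{inserting} the waves.

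\medskip
\noindent\textit{The shear operation.} Let $\tau\perp\xi$ be constant unit vectors. Let $r,\phi$ be continuous on $\Omega$, with either $r>0$, or $r\geq0$ and $\phi\equiv0$. Assume that $\alpha=\sqrt r+|\phi|/r$ is bounded, the last term being omitted in the second case. We claim that some correction has the following effect, up to negligible errors:
\begin{equation}\label{eq:op}
\begin{gathered}
\tilde\rho=\rho,\qquad\tilde h=h,\qquad\tilde R=R-r\,\tau\otimes\tau,\\
|\tilde v-v|\leq C\alpha,\qquad|\tilde\varphi-\varphi+\phi\tau|\leq C\alpha\,|\xi\cdot R\tau|.
\end{gathered}
\end{equation}

Fix $b\in C_c(0,1)$ with $\int b=0$, $\int b^2=\frac12$ and $b_3:=\int b^3>0$. For $s\in\R$ put $k^\pm=2+s_\pm/b_3$ and
\[
g(s,\theta)=k^+b\big((k^+)^2\theta\big)-k^-b\big((k^-)^2(\theta-\tfrac12)\big),\qquad0\leq\theta\leq1.
\]
The two terms have disjoint supports. Thus $\av g=0$, $\av{g^2}=1$, $\av{g^3}=s$ and $|g|\leq C(1+|s|)$. Define
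\[
\psi_j=\chi_j\sqrt{r/\rho}\;g(s,\theta),\qquad s=\frac{2\phi\sqrt\rho}{r^{3/2}\sum_i\chi_i^3},
\]
with $s=0$ if $\phi\equiv0$. Since $\sum\chi_i^3\geq N_0^{-1/2}$, we have $|\psi_j|\leq C\alpha$. Moreover $\sum_j\rho\av{\psi_j^2}=r$ and $\sum_j\frac12\rho\av{\psi_j^3}=\phi$.

Let $\sigma_j$ be the value of $v\cdot\xi$ at the center of $B_j$. We go through the $N_0$ families one after another. On $B_j$ we form the wave of Lemma \ref{l:shear} for the current state and the profile $\psi_j$, project it orthogonally onto $\cN(\sigma_j,\xi)$, and insert it. All states that occur are bounded independently of the covering. The projection therefore causes an error at most a constant times $|v\cdot\xi-\sigma_j|$, where $v$ is the current velocity. The waves of Lemma \ref{l:shear} do not change $v\cdot\xi$, $\rho$ or $\xi\cdot R\tau$. By induction over the families, all errors are negligible if the covering is fine enough and the insertions are accurate enough. Summing the effects of the waves gives \eqref{eq:op}.

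\medskip
\noindent\textit{Step 1: sound waves.} Let $c_*=2c(\rho)/(\gamma-1)$, and let $c_1$ be the minimum of $c_*/(2\sqrt d)$ over $|\rho-\rho_*|\leq\rho_*/2$. Let $\varphi^0$ be the point nearest to $\varphi$ in the closed ball of radius $c_1h$ about the origin. Put $h'=\min\{h/2,(\delta')^2/4\}$. Since $\sum_i|\varphi^0_i|\leq c_*h/2$, there are continuous functions $h_\xi\geq0$, indexed by $\xi\in\{\pm e_1,\dots,\pm e_d\}$, with
\[
\sum_\xi h_\xi=h-h',\qquad c_*\sum_\xi h_\xi\,\xi=\varphi^0.
\]
Indeed, take $h_{\pm e_i}=(\varphi^0_i)_\pm/c_*$ and distribute the rest of $h-h'$ equally.

Choose the covering so that $v$ and $c(\rho)$ oscillate by at most $\frac14\inf_{B_j}\sqrt\delta$ on $B_j$. We go through the $2d$ directions and the $N_0$ families one after another. On $B_j$ we insert the wave of Lemma \ref{l:sound} for the current state. We take $h_0=\chi_j^2h_\xi\leq\ep_0\delta$, and as $\sigma$ we take the original value of $v\cdot\xi+c$ at the center of $B_j$.

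By induction over these $2dN_0$ insertions, $\rho$ and $v$ move by at most $C\sqrt{\ep_0\delta}$. If $\ep_0$ is small, $\Delta\leq\sqrt\delta$ holds throughout, and so $R$ moves by at most $C\sqrt{\ep_0}\,\delta$. We fix $\ep_0$ so that $\rho$ moves by at most $\rho_*\sqrt\delta/48$ and each entry of $R$ by at most $\delta/(4d)$. The change of $c$ affects the flux only by $O(\delta^{3/2})$. The new state thus satisfies
\[
R_{ii}\geq\tfrac78\delta,\qquad|R_{ij}|\leq\frac\delta{2d}\quad(i\neq j),\qquad|\varphi|\leq C\delta A,
\]
where $A$ is the original amplitude. The new $h$ equals $h'$ up to a negligible error.

\medskip
\noindent\textit{Step 2: the off-diagonal entries.} For each $i<j$ and both signs, apply the shear operation with $\tau=(e_i\pm e_j)/\sqrt2$, $r=2(R_{ij})_\pm$ and $\phi=0$. The off-diagonal entries become negligible, and the diagonal ones stay above $\delta/4$. The velocity moves by $O(\sqrt\delta)$ and the flux by $O(\delta^{3/2})$.

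\medskip
\noindent\textit{Step 3: the diagonal entries and the flux.} For each $i$ apply the shear operation with $\tau=e_i$, with $\xi$ another coordinate vector, and with $r=R_{ii}-\delta'\geq\delta/8$ and $\phi=\varphi_i$. Here $\alpha\leq CA$ is bounded and $\xi\cdot R\tau$ is negligible. Hence $R-\delta'\id$ and $\varphi$ become negligible, while $v$ moves by at most $CA$. Steps 2 and 3 change $\rho$ and $h$ only negligibly. This proves Lemma \ref{l:stage}.\qed

\subsection{From subsolutions to solutions}

\begin{proof}[Proof of Proposition \ref{p:main}]
Let $\delta_n=16^{1-n}\eta\,\delta$ for $n\geq1$, where $\eta=\min\{1/(8d),\ep_0/2\}$. Apply Lemma \ref{l:stage} successively with $\delta'=\delta_n$. The $n$-th result $Z_n$ is a subsolution of size $\delta_n/2$, with amplitude at most $C\sqrt{\delta_n}$. The square roots of all the sizes, including the initial one, add up to at most $2\sqrt\delta$. Thus the density moves by at most $\rho_*\sqrt\delta/12$ in total, and the lemma remains applicable. The densities and velocities converge uniformly, and the defects tend to zero uniformly. The limit is a solution of \eqref{eq:lin} of the form $\cZ(\tilde U)$ with the stated properties.
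\end{proof}

\section{The existence of a subsolution}\label{s:main}

\subsection{Basic outline}

The three branches of the wave give a subsolution in $\Omega_0$. Its amplitude need not tend to zero at the folds, so the resulting solution could be discontinuous all along them. We therefore proceed as follows.
\begin{itemize}
\item[(i)] We cover the folds by thin cones which carry a tiny stress. The folds then lie inside the oscillating region.
\item[(ii)] On the sides of the cones we arrange $|\varphi|\leq c_1h$.
\item[(iii)] The added stress emits sound. We account for it by solving the Euler system with a small force.
\item[(iv)] We restore the energy balance inside $\Omega_0$.
\end{itemize}
From now on $\Lambda=10d/(3-\gamma)$, which fixes $\ep_0$ and $c_1$. Compact subsets of $\Omega_0$ are allowed to reach $t=T_1$.

\subsection{The region between the folds}

Consider $\cZ(U_1)-\cZ(U_2)+\cZ(U_3)$ in $\Omega_0$, extended by $\cZ(\overline U)$. This function is continuous and solves \eqref{eq:lin} classically off $\Gamma\cup\Sigma_0$. Hence it is a distributional solution. Its first two components are $\overline U$. By Lemma \ref{l:three}, its defect is $O(\mu)$, the matrix $R$ is diagonal, and
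\[
R_{11}=(\gamma+1+o(1))\mu,\qquad\tfrac12\tr R+\kappa h=(2+o(1))\mu.
\]
Put $\delta^0=\frac{3-\gamma}{2(d-1)}\mu$. We change $P$ so that $h=\frac12\ep_0\delta^0$, and we change $S_{22}=\dots=S_{dd}$ so that $E$ keeps its value. Nothing depends on $y$, so the result $Z^0$ still solves \eqref{eq:lin}. For $j\geq2$ it has
\[
R_{jj}=\Big(2-\frac{\kappa\ep_0}{d-1}+o(1)\Big)\delta^0.
\]
We fix $T_1$ so close to $T$ that $\delta^0\leq\frac12$, that $|\overline\rho-\rho_*|\leq\rho_*/8$ within distance $T_1-T$ of $\Omega_0$, and that the defect of $Z^0$ satisfies
\begin{equation}\label{eq:Z0}
\tfrac32\delta^0\leq R_{ii}\leq(\Lambda-1)\delta^0,\qquad R_{ij}=0\quad(i\neq j),\qquad h=\tfrac12\ep_0\delta^0,\qquad|\varphi|\leq C\delta^0.
\end{equation}
The assumption $\gamma<3$ is used only here.

We also need a smooth background for $t>T$. Let $\vartheta=(x_1-x_l)/(x_r-x_l)$. Let $\hat U$ equal $U_1$ for $\vartheta\leq\frac13$ and $U_3$ for $\vartheta\geq\frac23$, with a smooth convex combination of the two in between. Then $\hat U=\overline U$ outside $\Omega_0$. The residual
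\[
\hat f=\pat\hat U+\Div F(\hat U)
\]
is smooth and supported in $\{\frac13\leq\vartheta\leq\frac23\}$. For some locally bounded function $C(t)$ on $(T,T_1]$,
\begin{equation}\label{eq:hat}
|\overline U-\hat U|\leq C(t)\,\delta^0.
\end{equation}
Indeed, for $0<\vartheta\leq\frac13$ we have $\overline U-\hat U=U_3-U_2$, and $\lambda_1-\lambda_2$ is bounded below locally in time. The case $\frac23\leq\vartheta<1$ is symmetric. In between, $\delta^0$ is bounded below locally in time.

\subsection{Thin cones}

Put $\kappa_1=d+\frac12\kappa\ep_0$, and let $\hat v$ be the velocity of $\hat U$.

\begin{lemma}\label{l:cone}
There are $M,\nu>0$ with the following property. For every $z_0\in\Gamma$ there exist
\begin{itemize}
\item a smooth function $0\leq N\leq1$ with $N(z_0)>0$, supported as close to $z_0$ as we like,
\item a smooth arc $\Sigma_N$ of the form $t\mapsto(t,x(t))$,
\item a compact set $K_N\subset\Omega_0$,
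\end{itemize}
such that for every $C^1$ field $v$ with $|v-\hat v|\leq\nu$ and $|\nabla(v-\hat v)|\leq1$ there is a continuous field $\varphi_N$ satisfying:
\begin{itemize}
\item[(i)] $|\varphi_N|\leq MN$;
\item[(ii)] the distribution
\[
f_N=\kappa_1(\pat+v\cdot\nabla)N+(\kappa_1+2)N\Div v+\Div\varphi_N
\]
is a continuous function, supported in $K_N$ and bounded independently of $v$;
\item[(iii)] every zero of $N$ outside $\overline{\Omega_0}\cup\Sigma_N$ has a neighborhood in which $|\varphi_N|\leq\frac12c_1\ep_0N$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $z_0=(t_0,x_r(t_0),0)$. The left fold is treated in the same way after reflecting $x_1$. For small $\ell>0$ and $\nu\in(0,1]$ put
\[
s=x_r(t)-x_1+\ell^2-(t-t_0)^2,\qquad r=|y|,\qquad\omega=s^2-r^2/\nu^2,\qquad\Phi(\omega)=e^{-1/\omega}.
\]
Let $N^0=\Phi(\omega)$ in the cone $r<\nu s$, and $N^0=0$ elsewhere. We work in the region $|t-t_0|\leq3\ell$, $s\leq3\ell^2$. The constants below do not depend on $z_0,\ell,\nu$. Define
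\[
g=\kappa_1(\pat+v\cdot\nabla)N^0+(\kappa_1+2)N^0\Div v.
\]
The functions $v$ and $\dot x_r$ are bounded, and the $y$-component of $v$ has length at most $\nu$. Hence $|(\pat+v\cdot\nabla)\omega|\leq Cs$ in the cone. Moreover $\Phi\leq s^4\Phi'$, and $s^3|\Div v|\leq1$ once $\ell$ is small, depending on $t_0$. It follows that
\begin{equation}\label{eq:g}
|g|\leq Cs\,\Phi'(\omega).
\end{equation}

We first remove $g$ near the side of the cone. For $\nu s/4\leq r\leq\nu s$, integrate along rays in $y$ and set
\[
a=r^{2-d}\int_r^{\nu s}g\,\tilde r^{\,d-2}\,{\rm d}\tilde r.
\]
Then $\Div_y(a\,y/r)=-g$. We have $\partial_r\Phi(\omega)=-2r\Phi'/\nu^2$ and $s\leq4r/\nu$, so \eqref{eq:g} gives $|a|\leq C\nu N^0$. Let $\chi$ be a smooth cutoff, equal to $0$ below $\frac14$ and to $1$ above $\frac12$. Put $\varphi_y=\chi(r/(\nu s))\,a\,y/r$ in the cone and $\varphi_y=0$ elsewhere. The remainder
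\[
\tilde g=g+\Div_y\varphi_y=(1-\chi)g+\frac{\chi'a}{\nu s}
\]
is supported in $\{r\leq\nu s/2\}$ and again satisfies \eqref{eq:g}.

We remove it by the axial flux $\varphi_1=\int_{x_1}^\infty\tilde g\,{\rm d}x_1$. This flux is also supported in $\{r\leq\nu s/2\}$. Since $\partial_s\Phi(\omega)=2s\Phi'$, it satisfies $|\varphi_1|\leq CN^0$. The field $\varphi^0=(\varphi_1,\varphi_y)$ is continuous, and $g+\Div\varphi^0=0$.

Take a cutoff $\chi_1(t,s)$ which equals $1$ for $|t-t_0|\leq2\ell$, $s\leq2\ell^2$, and is supported in the region under consideration. Set $N=\chi_1N^0$ and $\varphi_N=\chi_1\varphi^0$. Then (i) holds, and
\[
f_N=\kappa_1N^0(\pat+v\cdot\nabla)\chi_1+\varphi^0\cdot\nabla\chi_1.
\]
Where the supports of $N^0$ and $\nabla_{t,x}\chi_1$ meet, we have $\ell^2\leq x_r-x_1\leq11\ell^2$. This gives (ii) for small $\ell$.

Let $\Sigma_N=\{s=0,\ y=0,\ |t-t_0|\leq\ell\}$. A point of the support of $N$ outside $\overline{\Omega_0}$ has $s<\ell^2$ and $|t-t_0|<\ell$, so $\chi_1=1$ there. If it is a zero of $N$ and is not on $\Sigma_N$, then $r=\nu s>0$. Near such a point $\varphi_1=0$ and $|\varphi_N|\leq C\nu N$. Choosing $\nu$ with $C\nu\leq\frac12c_1\ep_0$ gives (iii).
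\end{proof}

We require the support of $N$ to lie within distance $(t_0-T)/2$ of $z_0$. The part of $\Gamma$ over each dyadic interval of $t-T$ is compact, so it is covered by finitely many sets $\{N>0\}$. We obtain a sequence $N_j$ whose supports accumulate only at $\Sigma_0$ and for which
\begin{equation}\label{eq:Omega}
\Gamma\subset\Omega:=\Omega_0\cup\bigcup_j\{N_j>0\}.
\end{equation}

\subsection{The emitted sound}

For weights $\beta_j>0$ put $\delta^1=\sum_j\beta_jN_j$.

\begin{lemma}\label{l:W}
Let $b$ be a positive continuous function on $(T,T_1]$. The weights $\beta_j$ can be chosen, below any prescribed positive numbers, so that the equation
\begin{equation}\label{eq:forced}
\pat V+\Div F(V)=\hat f-(0,2\nabla\delta^1),\qquad T<t\leq T_1,
\end{equation}
has a $C^1$ solution $V=\hat U+W$ with $|W|+|\nabla_{t,x}W|\leq b(t)$.
\end{lemma}
\begin{proof}
We add the cones one at a time, starting from $V_0=\hat U$. Suppose that $V_{j-1}$ is a smooth solution for the first $j-1$ cones, constant for large $|x_1|$ and with density bounded below. The function $N_j$ vanishes before some time $t_j>T$. On $[t_j,T_1]$ we solve the equation with the additional force $-(0,2\beta_j\nabla N_j)$ and the datum $V_{j-1}(t_j)$.

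The system is symmetrizable hyperbolic. By the standard existence and stability theory in $H^k$, $k>\frac d2+1$, see \cite{Ka} or \cite{Daf}, for small $\beta_j$ there is a smooth solution $V_j$ on all of $[t_j,T_1]$, and $V_j\to V_{j-1}$ in $C^1$ as $\beta_j\to0$. Set $V_j=V_{j-1}$ for $t\leq t_j$. We may assume that $b$ is less than half the infimum of $\hat\rho$. Choose $\beta_j$ so that $V_j-V_{j-1}$ and its gradient together are bounded by $2^{-j}b(t)$. The limit $V$ solves \eqref{eq:forced}.
\end{proof}

We take $b(t)\to0$ as $t\to T$, and $b$ so small that the velocity $v$ of $V$ satisfies the assumptions of Lemma \ref{l:cone}. We also require $\sum\beta_j\leq\frac12$. Put $\varphi^1=\sum\beta_j\varphi_{N_j}$ and
\[
Z^1=\big(0,\ 0,\ 2\delta^1\id,\ \tfrac12\ep_0\delta^1,\ (\kappa_1+2)\delta^1v+\varphi^1\big).
\]
The energy of $Z^1$ is $E=\kappa_1\delta^1$. By \eqref{eq:forced}, the function $\cZ(V)-\cZ(\hat U)+Z^1$ solves the first two equations in \eqref{eq:lin}. For the third, multiply \eqref{eq:forced} by $D\cE(V)$ and the equation for $\hat U$ by $D\cE(\hat U)$. The momentum component of $D\cE(V)$ is $v$, so we find
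\begin{equation}\label{eq:f}
\pat E+\Div q=f:=\sum_j\beta_jf_{N_j}+\big(D\cE(V)-D\cE(\hat U)\big)\cdot\hat f.
\end{equation}

\subsection{The energy balance}

The error $f$ is supported in $\Omega_0$, where it can be stored in the transversal stress.

\begin{lemma}\label{l:store}
Let $K\subset\Omega_0$ be compact and let $f$ be continuous and supported in $K$. There is a continuous $Z^f=(0,0,S,0,q)$ with
\[
\Div S=0,\qquad\pat E+\Div q=-f,\qquad|Z^f|\leq C_K\,\delta^0\sup|f|.
\]
\end{lemma}
\begin{proof}
Let $\bar f$ be the mean of $f$ in $y$. Successive integration in $x_2,\dots,x_d$ gives a continuous $q_y$ with $\Div_yq_y=\bar f-f$ and $|q_y|\leq C\sup_y|f|$. Put $l=x_r-x_l$ and define, in the variables $(t,\vartheta)$,
\begin{gather*}
E(t,\vartheta)=-\frac1{l(t)}\int_T^tl(t')\bar f(t',\vartheta)\,{\rm d}t',\\
q_1=(\dot x_l+\vartheta\dot l)E,\qquad S=\frac{2E}{d-1}(\id-e_1\otimes e_1).
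\end{gather*}
Then $\pat E+\partial_1q_1=-\bar f$ in the original variables, and $\Div S=0$. All these functions are supported in a compact subset of $\Omega_0$ determined by $K$, on which $\delta^0$ is bounded below.
\end{proof}

Split the last term of \eqref{eq:f} by a dyadic partition of unity in $t-T$. This writes $f$ as a locally finite sum of pieces. Each piece is supported in a compact subset of $\Omega_0$ which does not depend on $b$ or on the weights. Each is as small as we like if $b$ and the weights are small enough. Given $\eta>0$, we can therefore choose first $b$ and then the weights so that the sum $Z^2$ of the corresponding functions $Z^f$ converges uniformly and
\[
|Z^2|\leq\eta\,\delta^0,\qquad|W|\leq\eta,\qquad|W|\,|\overline U-\hat U|\leq\eta\,\delta^0.
\]
For the last inequality we used \eqref{eq:hat}.

\subsection{Construction of the solution}

Define $Z=Z^0$ for $t\leq T$ and
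\[
Z=Z^0+\cZ(V)-\cZ(\hat U)+Z^1+Z^2\qquad\text{for }t>T.
\]
This function is bounded and continuous, also across $t=T$. It solves \eqref{eq:lin} on both sides of $t=T$, and hence in $\cQ$. Its first two components are $\overline U+W$, where $W=0$ for $t\leq T$. We have
\[
\cZ(\overline U)+\cZ(\hat U+W)-\cZ(\hat U)-\cZ(\overline U+W)=O\big(|W|\,|\overline U-\hat U|\big),
\]
and consequently
\[
Z-\cZ(\overline U+W)=\big(Z^0-\cZ(\overline U)\big)+Z^1+O(\eta\,\delta^0).
\]
Put $\delta=\delta^0+\delta^1$. This function is continuous, is positive exactly on the set $\Omega$ from \eqref{eq:Omega}, and is at most $1$. If $R^0$ is the stress of $Z^0$, the defect of $Z$ satisfies
\[
R=R^0+2\delta^1\id+O(\eta\,\delta^0),\qquad h=\tfrac12\ep_0\delta+O(\eta\,\delta^0),\qquad|\varphi|\leq C\delta.
\]
By \eqref{eq:Z0}, for small $\eta$ the function $Z$ is a subsolution of size $\delta$ in $\Omega\cap\cQ$, and $|\rho-\rho_*|\leq\rho_*/4$ there. Outside $\Omega_0$ we have exactly
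\begin{equation}\label{eq:out}
h=\tfrac12\ep_0\delta^1,\qquad\varphi=\varphi^1.
\end{equation}

Let $(\tilde\rho,\tilde v)$ be the solution given by Proposition \ref{p:main}. It equals the compression wave for $t\leq T$, and so it satisfies (i) of Theorem \ref{t:main}. It is continuous in $\Omega$ and equals the continuous function $\overline U+W$ outside $\Omega$. Since $\delta$ vanishes on $\partial\Omega$ and $|\tilde\rho-\rho|\leq C\sqrt\delta$, the density is continuous everywhere. This is (ii).

Now let $z\in\partial\Omega\cap\cQ$ lie neither on $\Sigma_0$ nor on any of the arcs $\Sigma_{N_j}$. Its time coordinate exceeds $T$, and $z\notin\overline{\Omega_0}$ by \eqref{eq:Omega}. Only finitely many $N_j$ are non-zero near $z$, and all of them vanish at $z$. By Lemma \ref{l:cone}(iii) and \eqref{eq:out}, we have $|\varphi|\leq c_1h$ near $z$. Thus $A=\sqrt\delta$ there, and $\tilde v$ is continuous at $z$. Each time $t>T$ meets only finitely many arcs, and for $t\leq T$ the solution is continuous in $x$. This is (iii).

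We have constructed one solution as in Theorem \ref{t:main}. It remains to show that there are infinitely many.

\section{The exceptional points}\label{s:last}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Suppose that $U$ is such a solution. We may assume $T'\leq T_1$. By weak-strong uniqueness, $U$ is the compression wave for $t<T$. By continuity the same holds at $t=T$ off $\Sigma_0$.

We first show that $U=U_3$ for $x_1\geq x_l(t)$. Let $\eta$ be the relative energy of $U$ with respect to $U_3$, and let $Q$ be its flux, see \cite[Chapter 5]{Daf}. On any region where $U_3$ is Lipschitz, $\eta$ is comparable to $|U-U_3|^2$ and
\[
\pat\eta+\Div Q\leq C\eta,\qquad|Q|\leq C\eta,\qquad Q_1\leq\big(\lambda_3+C|U-U_3|\big)\eta.
\]
The last inequality follows from Taylor's formula, because $\lambda_3$ is the largest eigenvalue of $DF_1(U_3)$, and this matrix is symmetric with respect to $D^2\cE(U_3)$.

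Fix $t_2\in(T,T')$, a label $u$ slightly larger than $u_r(t_2)$, and a small $\ep>0$. Put $Y(t)=X(t,u)+\ep(t-T)$. The branch $U_3$ is smooth on $\{T\leq t\leq t_2,\ x_1\geq Y(t)\}$. Let $t'\in[T,t_2]$ be the largest time up to which $U=U_3$ on this set, and suppose $t'<t_2$. Since $\lambda^0$ decreases near $u$, we have $\lambda_3\leq\dot Y-\ep$ just to the right of $Y$. By continuity and periodicity there is $s_0>0$ such that
\[
Q_1\leq\dot Y\eta\qquad\text{for }0\leq x_1-Y\leq s_0,\quad t'\leq t\leq t'+s_0.
\]
Test the inequality for $\eta$ with $\min\{x_1-Y,\ s_0,\ L-x_1-Ct\}_+$, where $L$ is arbitrary. Gronwall's lemma gives $\eta=0$ for $x_1\geq Y$ beyond the time $t'$, a contradiction. Letting $\ep\to0$ and $u\to u_r(t_2)$ proves the claim.

Let $V(t)=\cU(\lambda^0(u_r(t)))$ be the state on the left fold. Denote its density, first velocity component and sound speed by $\rho_V$, $v_V$ and $c_V$. Then $\dot x_l=v_V+c_V$. Define the linear form $\ell(t)U=(c_V-v_V)\rho+m_1$. We have $\ell\,\cU'=2c_V\rho_\lambda>0$, and $\lambda^0(u_r(t))$ has negative derivative. Hence $\ell\dot V<0$. In the variables $(t,s)$ with $s=x_1-x_l(t)$, and with a bar denoting the mean in $y$, the Euler system gives
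\begin{gather*}
\pat\,\overline{\ell(U-V)}+\partial_s\overline G=-\ell\dot V+\dot\ell\,\overline{(U-V)},\\
G=\rho(v_1-v_V)^2+p(\rho)-p(\rho_V)-p'(\rho_V)(\rho-\rho_V)\geq0.
\end{gather*}
Integrate over $[t_1,t_2]\times[-a,0]$, where $T<t_1<t_2<T'$. The function $U$ is continuous and equals $V$ at $s=0$. Therefore
\[
-\int_{t_1}^{t_2}\overline G(t,-a)\,{\rm d}t=a\int_{t_1}^{t_2}(-\ell\dot V)\,{\rm d}t+o(a)\qquad\text{as }a\to0.
\]
For small $a$ the right-hand side is positive, while the left-hand side is not. This contradiction proves the theorem.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:main}]
By Theorem \ref{t:sharp}, the solution constructed in Section \ref{s:main} has an essential discontinuity at some point with time coordinate $t>T$. By (iii), the set of such points at that time is a finite subset of $\R\times\T^{d-1}$. Only finitely many translations of $\T^{d-1}$ can preserve a non-empty finite set. The translates of the solution in $y$ therefore include uncountably many distinct solutions. All of them have the same initial data and satisfy (i)--(iii).
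\end{proof}

\begin{thebibliography}{99}

\bibitem{Br} Y. Brenier, Averaged multivalued solutions for scalar conservation laws, \textit{SIAM J. Numer. Anal.} 21 (1984).

\bibitem{CVY} R. M. Chen, A. F. Vasseur, C. Yu, Non-uniqueness for continuous solutions to 1D hyperbolic systems, arXiv:2407.02927.

\bibitem{CDK} E. Chiodaroli, C. De Lellis, O. Kreml, Global ill-posedness of the isentropic system of gas dynamics, \textit{Comm. Pure Appl. Math.} 68 (2015).

\bibitem{CKMS} E. Chiodaroli, O. Kreml, V. M\'acha, S. Schwarzacher, Non-uniqueness of admissible weak solutions to the compressible Euler equations with smooth initial data, \textit{Trans. Amer. Math. Soc.} 374 (2021).

\bibitem{Daf} C. M. Dafermos, \textit{Hyperbolic Conservation Laws in Continuum Physics}, 4th ed., Springer, 2016.

\bibitem{Daf2} C. M. Dafermos, Continuous solutions for balance laws, \textit{Ric. Mat.} 55 (2006).

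\bibitem{DK} C. De Lellis, H. Kwon, On nonuniqueness of H\"older continuous globally dissipative Euler flows, \textit{Anal. PDE} 15 (2022).

\bibitem{DLSz1} C. De Lellis, L. Sz\'ekelyhidi, The Euler equations as a differential inclusion, \textit{Ann. of Math.} 170 (2009).

\bibitem{DLSz2} C. De Lellis, L. Sz\'ekelyhidi, On admissibility criteria for weak solutions of the Euler equations, \textit{Arch. Ration. Mech. Anal.} 195 (2010).

\bibitem{DLSz3} C. De Lellis, L. Sz\'ekelyhidi, Dissipative continuous Euler flows, \textit{Invent. Math.} 193 (2013).

\bibitem{GeKo} B. Gebhard, J. J. Kolumb\'an, On bounded two-dimensional globally dissipative Euler flows, arXiv:2109.14495.

\bibitem{GK} V. Giri, H. Kwon, On non-uniqueness of continuous entropy solutions to the isentropic compressible Euler equations, \textit{Arch. Ration. Mech. Anal.} 245 (2022).

\bibitem{Is} P. Isett, Nonuniqueness and existence of continuous, globally dissipative Euler flows, \textit{Arch. Ration. Mech. Anal.} 244 (2022).

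\bibitem{Ka} T. Kato, The Cauchy problem for quasi-linear symmetric hyperbolic systems, \textit{Arch. Ration. Mech. Anal.} 58 (1975).

\bibitem{KM} C. Klingenberg, S. Markfelder, Non-uniqueness of energy-conservative solutions to the isentropic compressible two-dimensional Euler equations, \textit{J. Hyperbolic Differ. Equ.} 15 (2018).

\bibitem{Leb} M.-P. Lebaud, Description de la formation d'un choc dans le $p$-syst\`eme, \textit{J. Math. Pures Appl.} 73 (1994).

\bibitem{MQ} S. Mao, P. Qu, An Onsager-type theorem for the compressible Euler equations, arXiv:2610.41499.

\bibitem{Ma} S. Markfelder, A new convex integration approach for the compressible Euler equations and failure of the local maximal dissipation criterion, arXiv:2311.00851.

\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings, \textit{Ann. of Math.} 60 (1954).

\bibitem{Ra} B. Rai\c t\u a, Potentials for $\mathcal A$-quasiconvexity, \textit{Calc. Var. Partial Differential Equations} 58 (2019).

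\bibitem{Si1} T. C. Sideris, Formation of singularities in three-dimensional compressible fluids, \textit{Comm. Math. Phys.} 101 (1985).

\bibitem{Si2} T. C. Sideris, Lifespan bounds and super-classical propagation for weak solutions of the three-dimensional compressible Euler equations, arXiv:2607.20290.

\end{thebibliography}

\end{document}
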